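\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[letterpaper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\Hh}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RS}{RS}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\supp}{supp}
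\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Sheaf quantization of $C^0$-Lagrangians\\ and Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the smoothness hypothesis from the sheaf quantization theorem of Guillermou and Viterbo. Let $L\subset T^*N$ be a compact set which is, only locally, the image of a smooth Lagrangian by a symplectic homeomorphism. We define the Liouville class of $L$. When it vanishes, we construct a complex of sheaves on $N\times\R$ with reduced singular support $L$, prove its uniqueness, and classify all sheaves with reduced singular support in $L$. This extends filtered Floer cohomology and its product to such Lagrangians. It also shows that $L\to N$ is a homotopy equivalence, and that every closed $C^0$-Lagrangian of $\R^{2n}$ has positive first Betti number.
\end{abstract}

\maketitle
\tableofcontents

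\section{Notations and basic definitions}

Throughout, $N$ is a closed connected manifold of dimension $n\geq1$ and $k$ is a field. The cotangent bundle $\pi:T^*N\to N$ has Liouville form $\lambda=p\,dq$ and zero section $0_N$. The following notion of Lagrangian is due to Humili\`ere, Leclercq and Seyfaddini \cite{HLS}.

\begin{defn}
A homeomorphism between open subsets of symplectic manifolds is \emph{symplectic} if it is locally a uniform limit of symplectic embeddings. A \emph{chart} for $L\subset T^*N$ is a symplectic homeomorphism $\varphi:V\to U$ between open subsets of $T^*N$ with $\varphi(V\cap0_N)=U\cap L$. We call $L$ a \emph{$C^0$-Lagrangian} if it is covered by charts. Two $C^0$-Lagrangians are \emph{transverse} if, near each common point, the pair is the image of the zero section and a fibre by a symplectic homeomorphism.
\end{defn}

Our $C^0$-Lagrangians are always compact and connected. Since the charts are local, $L$ is a topological manifold which is not assumed to be smoothable, or to be a limit of closed smooth Lagrangians. The form $\lambda$ cannot be restricted to $L$. We shall nevertheless define a \emph{Liouville class} $a_L(k)\in H^1(L;\R)$ in Section \ref{s4}. We say that $L$ is \emph{exact} if $a_L(k)=0$ for every field $k$.

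\begin{examples}
The first three assertions follow from Proposition \ref{class}.
\begin{enumerate}
\item For smooth $L$ we have $a_L(k)=[\lambda_{|L}]$, so exactness has its usual meaning.
\item If $H^1(L;\R)=0$, then $L$ is exact.
\item Exactness is preserved by homeomorphisms of $T^*N$ which are $C^0$-limits of compactly supported Hamiltonian diffeomorphisms.
\item Near the origin of $\R^2$, rotate the circle of radius $r$ by the angle $r^{-3}$. This symplectic homeomorphism sends a line to a spiral along which $\int\lambda$ diverges. So a $C^0$-Lagrangian need not have a continuous Legendrian lift, even locally.
\end{enumerate}
\end{examples}

Let $\T(T^*N)$ be the Tamarkin category: the left orthogonal, in the derived category of sheaves on $N\times\R$, of the objects with singular support in $\{\tau\leq0\}$. The \emph{reduced singular support} of $F$ is
$$\RS(F)=\overline{\{(x,\xi/\tau)\mid (x,t,\xi,\tau)\in SS(F),\ \tau>0\}}\subset T^*N .$$
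We write $\T_L$ for the category of objects with $\RS(F)\subset L$, and $\one_N=k_{N\times[0,+\infty[}$. When $N$ is a point we write $\T$ and $\one$; this is the category of filtered complexes. Translation in $t$ is denoted by $T_c$, and for $c\geq0$ there is a natural morphism $\tau_c:F\to T_cF$. The filtered complex of morphisms $\Hh(F,G)\in\T$ is defined by $\Hom(W,\Hh(F,G))=\Hom(W\otimes F,G)$.

\begin{thm}[Main theorem]\label{main}
Every exact $C^0$-Lagrangian $L\subset T^*N$ has a quantization $\F_L\in\T(T^*N)$ with the following properties.
\begin{enumerate}
\item\label{m1} $\RS(\F_L)=L$.
\item\label{m2} $\F_L$ is simple (Definition \ref{simple}) and lies at finite interleaving distance from $\one_N$.
\item\label{m3} We have $\Hh(\F_L,\F_L)=H^*(N;k)\otimes\one$. The groups
$$FH^*(L_0,L_1;a,b):=H^*\Hom\big(k_{[a,b[},\Hh(\F_{L_0},\F_{L_1})\big)$$
extend the filtered Floer cohomology of smooth branes, and
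$$\colim_{a\to-\infty}FH^*(L_0,L_1;a,+\infty)=H^*(N;k).$$
If $L_0$ and $L_1$ are transverse, these groups are computed by a filtered complex freely generated by $L_0\cap L_1$.
\item\label{m4} Properties (\ref{m1}) and (\ref{m2}) determine $\F_L$ up to a translation $T_c$. Moreover $\V\mapsto\F_L\otimes\V$ is an equivalence from the category of locally constant sheaves on $N$ with values in $\T$ onto $\T_L$.
\item\label{m5} There is an associative product
$$FH^*(L_0,L_1;a,+\infty)\otimes FH^*(L_1,L_2;a',+\infty)\longrightarrow FH^*(L_0,L_2;a+a',+\infty).$$
It extends the pant product, and becomes the cup product as $a,a'\to-\infty$.
\end{enumerate}
\end{thm}

Exactness is necessary: a simple object can exist only if $a_L(k)=0$. The proof also gives topological statements in which neither sheaves nor the Liouville class appear.

\begin{thm}\label{top}
For a $C^0$-Lagrangian $L\subset T^*N$ the following are equivalent.
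\begin{enumerate}[(i)]
\item The map $\pi^*:H^1(N;\R)\to H^1(L;\R)$ is onto.
\item The translate of $L$ by some closed $1$-form has $a(\FF_2)=0$.
\item The projection $\pi:L\to N$ is a homotopy equivalence.
\end{enumerate}
\end{thm}

\begin{cor}\label{cors}
\begin{enumerate}[(a)]
\item No closed $C^0$-Lagrangian of $\R^{2n}$ is exact. In particular it has $H^1(L;\R)\neq0$, and it is not a sphere if $n\geq2$.
\item Two exact $C^0$-Lagrangians of $T^*N$ intersect. If they are transverse, they have at least $\dim H^*(N;k)$ common points.
\item Every $C^0$-Lagrangian of $T^*N$, exact or not, has positive displacement energy.
\end{enumerate}
\end{cor}

For smooth $L$ the quantization is due to Guillermou \cite{Gu} and Viterbo \cite{V}, and the comparison with Floer theory is the main theorem of \cite{V}. That comparison has since been raised to the $A_\infty$ level \cite{GVZ}, and versions over the Novikov ring are in \cite{IK,KPS}. The smooth cases of Theorem \ref{top} and Corollary \ref{cors} go back to Gromov \cite{Gr}, Chekanov \cite{Ch}, Abouzaid \cite{Ab} and Kragh \cite{Kr}.

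The closest earlier work on non-smooth objects is that of Asano and Ike \cite{AI} and of Guillermou and Viterbo \cite{GV}. They quantize images of smooth exact Lagrangians by global Hamiltonian homeomorphisms, and elements of the completion for the spectral distance. Global contact homeomorphisms are quantized in \cite{AIKL}. For smooth $L$, a uniqueness theorem among limits of constructible sheaves is proved in \cite{AGIV}. These quantizations are limits of \emph{global} smooth ones. No such approximation is available here, and as far as we know the statements above are new for Lagrangians given by local charts.

The idea of the proof is to quantize each chart and to glue. Two difficulties arise. First, a symplectic embedding which is $C^0$-close to the identity on a ball is not known to extend to a $C^0$-small Hamiltonian diffeomorphism, so the known continuity results do not apply. We replace them by a local argument which exchanges two factors of a product; a related trick appears in \cite{BHS}. Second, the Tamarkin categories of open sets do not form a sheaf, and we have no Legendrian on which to microlocalize. We show that they do form a sheaf along $L\times\{o\}\subset T^*N\times T^*S^1$. Gluing there produces a \emph{doubled} quantization, as in Guillermou's construction (see also \cite{NS,IK,Ta2}). We then push the second copy to infinity by an algebraic argument.

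\begin{rem}
The identification with holomorphic curve counts for smooth branes is quoted from \cite{V}, under its hypotheses and up to its sign conventions. It is not reproved here. We do not know whether $a_L(k)$ can depend on $k$. The proof of Theorem \ref{main} uses only $a_L(\FF_2)=a_L(k)=0$.
\end{rem}

\subsection*{Outline of the paper}
Section \ref{s2} collects the known results we use. Sections \ref{s3} and \ref{s4} are local: they treat the zero section, quantize the charts and define $a_L$. Sections \ref{s5} and \ref{s6} glue the local objects, and Section \ref{s7} studies the result as $t\to\pm\infty$. In Section \ref{s8} we prove Theorem \ref{top} and construct $\F_L$. Section \ref{s9} completes the proof of the main theorem, and Section \ref{s10} proves Corollary \ref{cors}.

\section{Recollections on the Tamarkin category}\label{s2}

We use stable $\infty$-categories and unbounded complexes. Functors are derived and $\Hom$ is a complex. We enlarge the universe when taking limits or colimits of categories. The letters $P,Q$ denote closed manifolds and $A$ denotes a complex of vector spaces. The symbols $\otimes$ and $\boxtimes$ include convolution in $t$.

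Put $I_a=k_{[0,a[}$, so that there is a triangle $I_a\otimes F\to F\xrightarrow{\tau_a}T_aF$. An object is \emph{torsion} if some $\tau_c$ vanishes on it. A \emph{$\delta$-interleaving} is a pair of morphisms $F\to T_\delta G$ and $G\to T_\delta F$ whose two composites are $\tau_{2\delta}$. Their cones are killed by $\tau_{4\delta}$. We have
\begin{equation}\label{complete}
\colim_{c\to+\infty}T_cF=0,\qquad \lim_{c\to-\infty}T_cF=0,\qquad \colim_{\eps\to0^+}T_{-\eps}F=F .
\end{equation}
In particular an object killed by every $\tau_\eps$ is zero. We shall use the following known results.

\smallskip\noindent
(T1) \emph{Singular support} \cite{KS,Ta,GS}. We have $\RS(F)=\emptyset$ only if $F=0$, and $\RS(F\boxtimes G)\subset\RS(F)\times\RS(G)$. The objects with singular support in a given closed set are stable under colimits.

\smallskip\noindent
(T2) \emph{Localization} \cite{Ta,Ku,KSZ}. For $U\subset T^*P$ open, let $\T(U)$ be the quotient of $\T(T^*P)$ by the objects with $\RS(F)\cap U=\emptyset$. The quotient functor has a fully faithful $\T$-linear left adjoint, and the associated projector $\Pi_U$ is given by a kernel. The image of $\Pi_U$ contains the objects whose $\RS$ is a compact subset of $U$, and they generate it under colimits. We have $\Pi_{U\times V}=\Pi_U\boxtimes\Pi_V$, so that $\T(U\times V)=\T(U)\otimes_\T\T(V)$.

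\smallskip\noindent
(T3) \emph{Hamiltonian isotopies} \cite{GKS,AI0,AI,Ku}. Let $H_s$, $s\in[0,1]$, be a Hamiltonian on $T^*P$ of the form $g_s(x)+\langle p,v_s(x)\rangle$ outside a compact set, with flow $\varphi_H^s$. It defines a $\T$-linear autoequivalence $\Phi_H$, compatibly with composition. This functor is given by a kernel, so it also acts on $\T(T^*P\times T^*Q)$. It moves $SS$ by the homogeneous lift of the flow, hence $\RS$ by $\varphi_H=\varphi^1_H$, and it preserves simple sheaves. If $H$ has the above form everywhere, $\Phi_H$ is the direct image by a diffeomorphism of $P\times\R$; in particular $\Phi_c=T_c$.

If $-b\leq H_s\leq a$ on $\varphi_H^s(\RS(F))$ for all $s$, there is an interleaving $T_{-b}F\to\Phi_HF\to T_aF$, natural in $F$. The first arrow is an isomorphism if $H_s=-b$ on these sets, and the second one is if $H_s=a$ on them.

\smallskip\noindent
(T4) \emph{Completeness} \cite{AI,GV}. The category $\T(T^*P)$ is complete for the interleaving distance.

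\smallskip
For $K$ compact we set $\T(K)=\colim_{U\supset K}\T(U)$. This is the quotient by the objects whose $\RS$ misses $K$. It is idempotent complete, because an idempotent is defined in some $\T(U)$, which has countable sums. ``Near $K$'' means ``in $\T(K)$''.

\begin{rem}\label{twist}
In Sections \ref{s5} to \ref{s7} the sheaves may be twisted along $N$ by a class $\beta\in H^2(N;k^\times)$. Facts (T1) to (T3) persist. Indeed the kernel of a short isotopy is supported near the diagonal, so it acts on twisted sheaves, and the projectors $\Pi_U$ are colimits of the functors $C_H$ below \cite{KSZ}. Over a ball of $N$ the twist disappears, so local statements are unaffected. We need the twist only in Section \ref{s8}, and not for $k=\FF_2$.
\end{rem}

\begin{lem}\label{cut}
\begin{enumerate}[(a)]
\item Let $H:T^*P\to[0,a]$ be autonomous with compact support. Let $C_HF$ and $C'_HF$ be the fibres of $F\to\Phi_HF$ and $\Phi_HF\to T_aF$, and put $S=\RS(F)\cup\varphi_H(\RS(F))$. There is a triangle $C_HF\to I_a\otimes F\to C'_HF$, and
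$$\RS(C_HF)\subset S\cap\supp H,\qquad \RS(C'_HF)\subset S\cap\supp(a-H).$$
\item If $H=H'$ on an open set $O$ invariant by both flows, then $\Phi_H\simeq\Phi_{H'}$ on $\T(O)$.
\item Given $\eps>0$, each point of $T^*Q$ has a neighbourhood $V$ such that $\tau_\eps$ vanishes on all objects of $\T(T^*P\times V)$. For $a\geq\eps$ we then have $I_a\otimes F\simeq F\oplus T_aF[-1]$ in this category.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose $H=0$ on an open set $O$. As $\RS(\Pi_OF)\subset\overline O$, the morphism $F\to\Phi_HF$ is invertible for $\Pi_OF$. Hence it is invertible in $\T(O)$ for every $F$. The same argument applies where $H=a$, which gives (a), and to $\Phi_{H'}^{-1}\Phi_H$, which gives (b). For (c), choose $V$ with $\overline V$ displaced by some $H$ with $0\leq H\leq\eps$. Represent $F$ by an object with $\RS$ in $T^*P\times\overline V$. Then $\tau_\eps$ factors through $\Phi_HF$, which vanishes in $\T(T^*P\times V)$.
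\end{proof}

We also need truncations in $t$. Let $F_{>C}$ be the projection of $F$ on the subcategory generated under colimits by the $k_{O\times[c,+\infty[}$, with $O\subset P$ open and $c>C$. Complete it to a triangle $F_{>C}\to F\to F_{\leq C}$. Then $F_{>C}$ vanishes for $t<C$, and $F_{\leq C}$ is constant in $t$ for $t>C$. Objects of $\T(T^*P)$ have zero proper direct image on $P$. So for $C<C'$,
\begin{equation}\label{semi}
\Hom(Z,Z')=0\quad\text{if $Z=0$ for $t<C'$ and $Z'$ is constant in $t$ for $t>C$.}
\end{equation}

For $W\in\T$, let $\sigma(W)\subset\R$ be the closed set where $W$ is not locally constant. If it is finite, truncation exhibits $W$ as an iterated extension of objects $A_c\otimes T_c\one$ with $c\in\sigma(W)$. We set
$$\Hom^\flat(F,G)=\colim_{a\to0}\Hom(I_a\otimes F,G).$$
A direct computation gives
\begin{equation}\label{flat}
\Hom^\flat(A\otimes\one,A'\otimes\one)=\Hom(A,A'),\qquad \Hom^\flat(W,A\otimes T_c\one)=0\ \text{ if }c\notin\sigma(W).
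\end{equation}

\begin{lem}\label{bars}
For each $\eps>0$, a torsion object $W\in\T$ is $\eps$-interleaved with a direct sum of objects $k_{[c,c'[}[d]$.
\end{lem}
\begin{proof}
Sample $c\mapsto\Hom(T_c\one,W)$ along $\eps\Z$. This gives a complex of graded $k[x]$-modules, with $x=\tau_\eps$, and the object of $\T$ that it defines is $\eps$-interleaved with $W$. Since $k[x]$ is hereditary, the complex is the sum of its cohomology modules. They are killed by a power of $x$, so they are direct sums of cyclic modules, and these give intervals.
\end{proof}

\section{The case of the zero section}\label{s3}

Fix $q\in0_Q$ and coordinates $(x,\xi)$ centred at $q$. Let $h\geq0$ be a smooth bump function on $Q$, with maximum $a$, such that the sets $\{h>t\}$, $0\leq t<a$, are concentric balls. The \emph{lens} $E_h=k_{\{0\leq t<h(x)\}}$ fits in a triangle
$$E_h\longrightarrow\one_Q\longrightarrow k_{\{t\geq h(x)\}} .$$
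The set $\RS(E_h)$ is compact, and is contained in the part of $0_Q\cup\mathrm{graph}(-dh)$ lying over $\supp h$. If $dh(q)\neq0$, then $E_h\to\one_Q$ is an isomorphism near $q$.

Let $\mathrm{pr}$ be the projection along $Q$. We have $\mathrm{pr}_!E_h=I_a[-\dim Q]$, hence
\begin{equation}\label{lens}
\Hom(F\boxtimes E_h,G\boxtimes\one_Q)=\Hom(I_a\otimes F,G).
\end{equation}
For $M\in\T(T^*P\times T^*Q)$ put $\langle M,E_h\rangle=\mathrm{pr}_!(M\otimes E_h)[\dim Q]$. Thus $\langle G\boxtimes\one_Q,E_h\rangle=I_a\otimes G$. The tensor product is non-characteristic and the direct image is proper on the support. So by \cite[\S5.4]{KS},
\begin{equation}\label{pair}
\RS\langle M,E_h\rangle\subset\{z\mid (z,-w)\in\RS(M)\text{ for some }w\in\RS(E_h)\}.
\end{equation}
Fix a decreasing sequence $h_j$ with $dh_j(q)\ne0$ such that $\RS(E_{h_j})$ shrinks to $q$, and write $E_j=E_{h_j}$.

\begin{prop}\label{hom}
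Let $K\subset T^*P$ be compact and $\RS(F)\subset K$. For all $M$ and $G$,
\begin{align*}
\Hom_{\T(K\times q)}(F\boxtimes\one_Q,M)&=\colim_j\Hom(F\boxtimes E_j,M),\\
\Hom_{\T(K\times q)}(F\boxtimes\one_Q,G\boxtimes\one_Q)&=\Hom^\flat(F,G).
\end{align*}
In the second line, $f:I_a\otimes F\to G$ corresponds to the composite of $f$ with the unique section of $I_a\otimes\one_Q\to\one_Q$ near $q$.
\end{prop}
\begin{proof}
Let $O$ be a neighbourhood of $K\times q$. For $j$ large, $\RS(F\boxtimes E_j)$ is compact in $O$, so $\Hom(F\boxtimes E_j,M)$ may be computed in $\T(O)$, by (T2). Take the colimit over $j$ and $O$. Since each $F\boxtimes E_j\to F\boxtimes\one_Q$ is invertible near $K\times q$, we get the first formula. The second follows from \eqref{lens}. The section is the unit $E_h\to I_a\otimes\one_Q$ of the adjunction \eqref{lens}, and it is unique by \eqref{flat}.
\end{proof}

\begin{lem}\label{scalar}
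Each neighbourhood $V$ of $q$ contains a neighbourhood $V'$ with the following property. Every morphism $\one_Q\to T_c\one_Q[d]$ of $\T(V)$ becomes, in $\T(V')$, a multiple of $\tau_c$ if $d=0$ and $c\geq0$, and zero otherwise. Moreover $\tau_c(\one_Q)\neq0$ in $\T(V)$ for small $c$.
\end{lem}
\begin{proof}
Take $j$ with $\RS(E_j)\subset V$, and $V'$ on which $E_j\to\one_Q$ is invertible. By (T2) and \eqref{lens}, the space of morphisms $E_j\to T_c\one_Q[d]$ in $\T(V)$ is $H^d\Hom(I_a,T_c\one)$, where $a=\max h_j$. This is a line spanned by $\tau_c$ if $d=0$ and $0\leq c<a$. It is zero otherwise.
\end{proof}

The next statement is the main local tool. It says that an object whose singular support is close to the zero section is, after doubling, close to a constant object.

\begin{prop}\label{exchange}
For each neighbourhood $U$ of $q$ there are a neighbourhood $V$ and a constant $C$ such that the following holds for all small $a>0$. Let $\delta\geq0$, and let $M\in\T(T^*P\times T^*Q)$ satisfy
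$$\RS(M)\cap(T^*P\times U)\subset\{|\xi|\leq\delta\}.$$
Then $I_a\otimes M$ is $C\delta$-interleaved in $\T(T^*P\times V)$ with $W\boxtimes\one_Q$, for some $W$ killed by $\tau_a$. The set $\RS(W)$ lies in the projection of $\RS(M)\cap(T^*P\times U)$.
\end{prop}
\begin{proof}
Assume that $U$ is the ball of radius $R$. On $U\times U$ use coordinates $(x,\xi,y,\eta)$, with norm $r$. The function $J=\langle x,\eta\rangle-\langle y,\xi\rangle$ generates the cotangent lift of the rotation in $(x,y)$, and it commutes with $r$. Let $H=\frac\pi2\chi(r)J$, where $\chi:\R\to[0,1]$ equals $1$ for $r\leq R/2$ and is supported in $r<R$.

On $\RS(M\boxtimes\one_Q)\cap\supp H$ we have $\eta=0$ and $|\xi|\leq\delta$. So $|H|\leq2R\delta$ on $\RS(M\boxtimes\one_Q)$, and $H$ is conserved by its flow. By (T3), $M\boxtimes\one_Q$ and $\Phi_H(M\boxtimes\one_Q)$ are $2R\delta$-interleaved.

On $\{r<R/2\}$, Lemma \ref{cut}(b) identifies $\Phi_H$ with the direct image by a quarter turn in $(x,y)$. There, $\Phi_H(M\boxtimes\one_Q)$ is the object which is constant in $x$ and equal to $M(\pm y)$ in $y$. Let $V$ be a ball with $V\times V\subset\{r<R/2\}$. Choose $h$ with maximum $a$ and $\RS(E_h)\subset V$, and pair both objects with $E_h$ in the variable $y$. By \eqref{pair} we get the required interleaving, with $W=\langle M(\pm y),E_h\rangle$. Finally $\tau_a(E_h)=0$.
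\end{proof}

For $M\in\T(\{q\})$, the set $\sigma_q(M)=\{t\mid(q,t,0,1)\in SS(M)\}$ is well defined. It satisfies the triangle inequality, and $\sigma_q(W\otimes\one_Q)=\sigma(W)$.

\begin{cor}\label{local}
\begin{enumerate}[(a)]
\item If $\RS(M)\subset0_Q$ near $q$, then near $q$ the object $M$ is a summand of $I_a\otimes M\simeq W\otimes\one_Q$ for some $W\in\T$. If also $\sigma_q(M)=\emptyset$, then $M=0$ near $q$.
\item Let $Z\in\T$ and let $S\subset\R$ be closed. Suppose $\Hom^\flat(W,Z)=0$ whenever $\sigma(W)$ is compact and disjoint from $S$. Then $\sigma(Z)\subset S$.
\item Suppose that over a neighbourhood of $q$ the object $M$ is a simple sheaf, in the sense of \cite[\S7.5]{KS}, along a Legendrian lift of $0_Q$. Then $M\simeq T_c\one_Q[d]$ near $q$, for some $c$ and $d$.
\end{enumerate}
\end{cor}
\begin{proof}
(a) Use Proposition \ref{exchange} with $\delta=0$ and Lemma \ref{cut}(c). We have $\sigma(W)=\sigma_q(M)\cup(\sigma_q(M)+a)$.

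(b) Let $[c,c']$ be disjoint from $S$, and let $W$ be the extension by zero of the restriction of $Z_{>c}$ to $]-\infty,c'[$. Then $\sigma(W)\subset[c,c']$, and the cone $Z'$ of $W\to Z$ has $\sigma(Z')\cap\,]c,c'[\,=\emptyset$. By Proposition \ref{hom}, $W\otimes\one_Q\to Z\otimes\one_Q$ vanishes near $q$. So $Z\otimes\one_Q$ is there a summand of $Z'\otimes\one_Q$, and $\sigma(Z)\subset\sigma(Z')$.

(c) Assume $\sigma_q(M)=\{0\}$. Then $\sigma(W)=\{0,a\}$ in (a). By \eqref{flat} and Proposition \ref{hom}, $W\otimes\one_Q$ splits near $q$ as $(A\otimes\one_Q)\oplus(A'\otimes T_a\one_Q)$, and all its summands have this form. For the summand $M$ we have $A'=0$, and simplicity gives $\dim H^*A=1$.
\end{proof}

\section{Symplectic homeomorphisms and the Liouville class}\label{s4}

A \emph{quantization} of an open topological embedding $\psi:U\to T^*Q$ is a $\T$-linear equivalence $\Psi:\T(U)\to\T(\psi U)$ with $\RS(\Psi F)=\psi(\RS F)$ for all $F$. It restricts to smaller open sets. By (T2) it also gives a quantization $\Psi\otimes\mathrm{id}$ of $\psi\times\mathrm{id}$. Recall from degree theory that if open embeddings $\psi_m$ converge uniformly to an open embedding $\psi$, then on each compact subset of $\psi(U)$ the inverses $\psi_m^{-1}$ are eventually defined and converge uniformly.

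\begin{prop}\label{rigid}
Let $U$ be a neighbourhood of $q$ and let $\psi:U\to T^*Q$ be an open embedding with $\psi(q)=q$ and $\psi(U\cap0_Q)=\psi(U)\cap0_Q$. Let $\psi_m$, indexed by $\mathbb N$ or $\mathbb N^2$, be open embeddings converging uniformly to $\psi$, with quantizations $\Psi_m$. Then there are a neighbourhood $V$ of $q$ and $(c_m,d_m)\in\R\times\Z$ such that the distance in $\T(V)$ between $\Psi_m\one_Q$ and $T_{c_m}\one_Q[d_m]$ tends to $0$.
\end{prop}
\begin{proof}
Put $M=\Psi_m\one_Q$, with $m$ large. All neighbourhoods and constants below are independent of $m$, except $\delta$, which tends to $0$. Note that Lemma \ref{scalar}, transported by $\Psi_m$, holds for $M$ with neighbourhoods independent of $m$.

By Proposition \ref{exchange} and Lemma \ref{bars}, there are $a>0$ and $V_1$ such that $I_a\otimes M$ is $\delta$-interleaved in $\T(V_1)$ with $W\otimes\one_Q$, where $W$ is a direct sum of shifted intervals. Choose $V_1'$ with $\psi_m(V_1')\subset V_1$. The object $I_a\otimes\one_Q$ is nonzero in $\T(V_1')$, so it is not killed by $\tau_{2b}$ for some $0<b\leq a$. The same then holds for $I_a\otimes M$ in $\T(V_1)$. Once $2\delta\leq b$, some summand $k_{[c,c'[}[d]$ of $W$ must therefore have $c'-c>b$.

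Choose $V_2\subset V_1$ on which $\tau_b=0$. In $\T(V_2)$ the object $T_c\one_Q[d]$ is a summand of $W\otimes\one_Q$, and $I_a\otimes M=M\oplus T_aM[-1]$. Hence $\tau_{2\delta}(\one_Q)$ is a sum of two morphisms, each factoring through a shifted translate of $M$. On a smaller neighbourhood both are multiples of $\tau_{2\delta}\neq0$, by Lemma \ref{scalar}, so one of them is nonzero. We obtain a shifted translate $M'$ of $M$ and morphisms
$$u:\one_Q\to T_\delta M',\qquad v:M'\to T_\delta\one_Q,\qquad vu=\tau_{2\delta}.$$
On a still smaller neighbourhood $V$ we have $uv=\kappa\tau_{2\delta}$ for a scalar $\kappa$. Then $\tau_{4\delta}=vuvu=\kappa\tau_{4\delta}$ on $\one_Q$, so $\kappa=1$ when $\delta$ is small.
\end{proof}

\begin{cor}\label{unique}
If $\Psi$ is a quantization of such a $\psi$, then $\Psi\one_Q\simeq T_c\one_Q[d]$ near $q$ for a unique pair $(c,d)$.
\end{cor}
\begin{proof}
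Apply the proposition to the constant sequence. By Lemma \ref{scalar} the pairs $(c_m,d_m)$ converge, and we may assume that the limit is $(0,0)$. The same lemma gives uniqueness.

With $M=\Psi\one_Q$, we thus have $\eps_m$-interleavings $u_m:T_{-\eps_m}\one_Q\to M$ and $v_m:M\to T_{\eps_m}\one_Q$ in $\T(V)$, where $\eps_m$ decreases to $0$. In $\T(V')$ we have $v_mu_{m+1}=\kappa_m\tau$. Composing with $u_m$ gives $\tau_{2\eps_m}u_{m+1}=\kappa_mu_m\tau$. Hence $\kappa_m\neq0$ for large $m$, and after rescaling the morphisms $u_m\tau:T_{-3\eps_m}\one_Q\to M$ are compatible. By \eqref{complete} they induce a morphism $\one_Q\to M$. Its cone is killed by every $\tau_\eps$, so it is an isomorphism.
\end{proof}

\begin{thm}\label{homeo}
Let $\varphi_m$ be compactly supported Hamiltonian diffeomorphisms of $T^*N$, with quantizations $\Phi_m$. Suppose that they converge uniformly near $z$ to an open embedding $\varphi$. Then there are a neighbourhood $V$ of $z$, a subsequence and pairs $(c_m,d_m)$ such that the functors $T_{c_m}\Phi_m[d_m]$ converge on $\T(V)$ to a quantization $\Phi$ of $\varphi_{|V}$.
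\end{thm}
\begin{proof}
The maps $\varphi_l^{-1}\varphi_m\times\mathrm{id}$ converge to the identity near the point $(z,-z)$ of the conormal bundle of the diagonal. Their quantizations send $\one_\Delta=k_{\Delta\times[0,+\infty[}$ to the kernel of $\Phi_l^{-1}\Phi_m$. A Hamiltonian diffeomorphism of $T^*(N\times N)$ takes this conormal bundle to the zero section near $(z,-z)$. By Corollary \ref{local}(c), it takes $\one_\Delta$ locally to a shifted translate of $\one_{N\times N}$.

Proposition \ref{rigid} now gives a neighbourhood $V_1$ of $z$ such that the distance from $\Pi_{V_1}\Phi_l^{-1}\Phi_m\Pi_{V_1}$ to a shifted translate of $\Pi_{V_1}$ tends to $0$. Take $V\Subset V_1$. For large $l,m$, the functor $\Phi_l^{-1}\Phi_m$ sends the image of $\Pi_V$ into that of $\Pi_{V_1}$. So the distance from $\Phi_m\Pi_V$ to a shifted translate of $\Phi_l\Pi_V$ tends to $0$. After extracting a subsequence and renormalizing the $\Phi_m$ inductively, the kernels $\Phi_m\Pi_V$ form a Cauchy sequence. Let $\Phi$ be a limit, given by (T4). Identify each $\T(O)$ with the image of $\Pi_O$.

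Let $F,G\in\T(V)$. The interleavings with $\Phi_m$ are natural and $\Phi_m$ is fully faithful. So the cone of $\Hh(F,G)\to\Hh(\Phi F,\Phi G)$ is killed by every $\tau_\eps$, and $\Phi$ is fully faithful.

Let $O\subset V$ be open. If $\RS(F)$ is compact in $O$, then $\RS(\Phi F)\subset\varphi(\RS F)$, because the condition $\RS\subset S$ is closed for the interleaving distance when $S$ is closed. By (T2), $\Phi$ maps $\T(O)$ into $\T(\varphi O)$. Conversely, suppose $\RS(G)$ is compact in $\varphi O$. Then $\Phi_m^{-1}G\in\T(O)$ for large $m$, and $\Phi\Phi_m^{-1}G$ converges to $G$. So an object right orthogonal to $\Phi\T(O)$ is right orthogonal to $G$. Hence $\Phi\T(O)=\T(\varphi O)$. Since $\RS(F)$ misses $O$ exactly when $F$ is right orthogonal to $\T(O)$, the functor $\Phi$ transports $\RS$ by $\varphi$.
\end{proof}

A symplectic embedding of a ball in $T^*\R^n$ agrees on any smaller ball with a compactly supported Hamiltonian diffeomorphism. So the theorem applies to every chart, near each point.

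\begin{defn}\label{simple}
An object is \emph{simple} along $L$ if, near each point of $L$, it is isomorphic to $\Phi(\one_N)$ for some quantization $\Phi$ of a chart.
\end{defn}

For smooth $L$ this agrees with the usual notion, by (T3) and Corollaries \ref{local}(c) and \ref{unique}. Cover $L$ by finitely many quantized charts $\Phi_i$, with images $U_i$ and with $L\cap U_i$ connected. Put $M_i=\Phi_i\one_N\in\T(U_i)$. Apply Corollary \ref{unique} to the changes of charts, composed with a diffeomorphism of $N$ to match base points. Near each point of $L\cap U_i\cap U_j$ we get
$$M_i\simeq T_{c_{ij}}M_j[d_{ij}],$$
and the locally constant functions $c_{ij}$ form a \v Cech cocycle.

\begin{defn}
The \emph{Liouville class} $a_L(k)\in H^1(L;\R)$ is the class of $(c_{ij})$.
\end{defn}

It does not depend on the choices, as one sees by taking the union of two atlases. It vanishes if there is a global simple object.

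\begin{prop}\label{class}
\begin{enumerate}[(a)]
\item If $L$ is smooth, $a_L(k)=[\lambda_{|L}]$.
\item If $\theta$ is a closed $1$-form on $N$, then $a_{L+\theta}(k)=a_L(k)+\pi^*[\theta]$.
\item If a homeomorphism $\varphi$ of $T^*N$ is a $C^0$-limit of compactly supported Hamiltonian diffeomorphisms, then $\varphi^*a_{\varphi(L)}(k)=a_L(k)$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) With smooth charts, $SS(M_i)$ is the cone over the lift $t=-f_i$, where $df_i=\lambda_{|L}$. So $c_{ij}=f_j-f_i$, which is the \v Cech cocycle of $\lambda_{|L}$.

(b) Write $\theta=dg_i$ locally, and replace $M_i$ by its direct image under $t\mapsto t-g_i(x)$.

(c) Refine the cover and extract a subsequence, so that $\varphi$ has quantizations $\lim_m T_{c^i_m}\Phi_m[d^i_m]$ on the $U_i$. They send the $M_i$ to simple objects along $\varphi(L)$. By Lemma \ref{scalar}, the new cocycle is $\lim_m(c_{ij}+c^i_m-c^j_m)$. It has the same periods as $(c_{ij})$.
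\end{proof}

\section{Gluing the local quantizations}\label{s5}

Fix a point $o$ of the zero section of $T^*S^1$, and write $\widetilde F=F\boxtimes\one_{S^1}$. For $K\subset L$ compact, put
$$\G(K)=\T(K\times o),$$
a quotient of $\T(T^*N\times T^*S^1)$. The \emph{support} of $F\in\G(K)$ is $\RS(F)\cap(K\times o)$, seen as a subset of $K$. By Lemma \ref{cut}(c), every $F\in\G(K)$ is a summand of $I_a\otimes F$ for every $a>0$. This is the purpose of the extra factor.

\begin{prop}\label{sheaf}
The categories $\G(K)$ are the sections over compact sets of a sheaf of $\infty$-categories $\G$ on $L$.
\end{prop}
\begin{proof}
Clearly $\G(\emptyset)=0$, and $\G(K)$ is the colimit of the $\G(K')$ over compact neighbourhoods $K'$ of $K$. By \cite[Theorem 7.3.4.9]{HTT}, it remains to show that for $K=K_1\cup K_2$,
\begin{equation}\label{MV}
\G(K)=\G(K_1)\times_{\G(K_1\cap K_2)}\G(K_2).
\end{equation}

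\emph{Step 1: objects of $\G(K)$ with disjoint supports are orthogonal.} A morphism $f:F\to G$ is defined in some $\T(O)$ with $\RS(F)\cap\RS(G)\cap O=\emptyset$. Let $\chi$ have values in $[0,1]$ and compact support in $O$, and equal $1$ near $K\times o$. Put $H=a\chi$. For small $a$, the set $\RS(C_HF)$ is compact in $O$ and misses $\RS(G)$. By (T2), the composite $C_HF\to F\to G$ is zero in $\T(O)$. But in $\G(K)$ the morphism $C_HF\simeq I_a\otimes F\to F$ has a section. So $f=0$.

\emph{Step 2: if the support of $F$ is a disjoint union $S_1\sqcup S_2$ of compact sets, then $F=F_1\oplus F_2$ with $F_i$ supported in $S_i$.} Take $\chi$ equal to $1$ near $S_1\times o$ and to $0$ near $S_2\times o$, and put $H=a\chi$. For small $a$, Lemma \ref{cut}(a) shows that $C_HF$ is supported in $S_1$ and $C'_HF$ in $S_2$. By Step 1, $I_a\otimes F$ is their direct sum, and the idempotent defining the summand $F$ is diagonal. Its two components split, since $\G(K)$ is idempotent complete.

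\emph{Step 3.} Let $\mathcal N_i\subset\G(K)$ consist of the objects whose support misses $K_i$, so that $\G(K_i)=\G(K)/\mathcal N_i$. By Steps 1 and 2, the kernel of $\G(K)\to\G(K_1\cap K_2)$ is the orthogonal sum $\mathcal N_1\times\mathcal N_2$. For a Verdier quotient by $\mathcal N$, the fibre of the map induced on $\Hom(F,G)$ is $\colim_{Z\in\mathcal N_{/G}}\Hom(F,Z)$. For $\mathcal N_1\times\mathcal N_2$ this is the sum of the corresponding terms for $\mathcal N_1$ and $\mathcal N_2$. So the functor in \eqref{MV} is fully faithful.

An object of the right-hand side is given by morphisms $F_1\leftarrow F\to F_2$ in $\G(K)$, where the fibre of $F\to F_i$ is $Z_{i1}\oplus Z_{i2}$ with $Z_{ij}\in\mathcal N_j$. It is the image of the cone of $Z_{12}\oplus Z_{21}\to F$.
\end{proof}

Let $\C\subset\G$ be the subsheaf of objects whose $\RS$ lies in $L\times0_{S^1}$ near $K\times o$. We have a functor $\T_L\to\C(L)$, $F\mapsto\widetilde F$.

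\begin{prop}\label{double}
\begin{enumerate}[(a)]
\item For $F\in\T_L$ and any $G$, we have $\Hom_{\G(L)}(\widetilde F,\widetilde G)=\Hom^\flat(F,G)$.
\item For $M\in\C(L)$ and $a>0$ small, there is $D\in\T_L$ with $\widetilde D\simeq M\oplus T_aM[-1]$.
\item For $z\in L\cap U_i$, we have $\Hom_{\C_z}(W\otimes\widetilde M_i,W'\otimes\widetilde M_i)=\Hom^\flat(W,W')$. Every object of the stalk $\C_z$ is a summand of some $W\otimes\widetilde M_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) is Proposition \ref{hom}. Part (c) is Proposition \ref{hom} and Corollary \ref{local}(a) for $Q=N\times S^1$, transported by $\Phi_i\otimes\mathrm{id}$.

For (b), represent $M$ by an object with $\RS(M)\cap(\Omega\times B)\subset L\times0_{S^1}$, where $\Omega\times B$ is a neighbourhood of $L\times o$. Let $H:T^*N\to[0,1]$ have compact support in $\Omega$ and equal $1$ near $L$. Let $M'$ be the fibre of $M\to\colim_s\Phi_H^sM$. Near $L\times T^*S^1$ this inductive system is $(T_sM)$, whose colimit vanishes. So $M'\simeq M$ in $\C(L)$. The argument of Lemma \ref{cut}(a), together with (T1), gives
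$$\RS(M')\cap(T^*N\times B)\subset L\times0_{S^1}.$$
Now apply Proposition \ref{exchange} with $P=N$, $Q=S^1$ and $\delta=0$.
\end{proof}

Until Section \ref{s8} we assume $a_L(k)=0$, and we translate the $\Phi_i$ so that all $c_{ij}$ vanish. Let $\C^0\subset\C$ be the subsheaf of objects locally of the form $A\otimes\widetilde M_i$. By Proposition \ref{double}(c) and \eqref{flat}, the functor $A\mapsto A\otimes\widetilde M_i$ is an equivalence $D(k)\to\C^0_z$ for all $z\in L\cap U_i$. Since $L$ has finite dimension, equivalences of sheaves are detected on stalks. So $\C^0$ is a locally constant sheaf of $k$-linear categories with stalk $D(k)$.

Such a sheaf is classified by a map from $L$ to $B\mathrm{Pic}(k)\simeq K(\Z,1)\times K(k^\times,2)$ (see \cite[Appendix A]{HA}). This amounts to two classes
$$\mu\in H^1(L;\Z),\qquad\alpha\in H^2(L;k^\times),$$
and $\C^0(L)$ is the category of complexes of local systems on $L$ twisted by $(\mu,\alpha)$. Twisting the sheaves on $N$ by $\beta$ replaces $\alpha$ by $\alpha+\pi^*\beta$. Tensoring with a local system $\E$ on $N$ acts on $\C^0(L)$ as tensoring with $\pi^*\E$.

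\section{Removal of the doubling}\label{s6}

Let $\T_L^0$ be the category of $F\in\T_L$ with $\widetilde F\in\C^0(L)$.

\begin{lem}\label{spec}
Let $F,G\in\T_L$. Suppose that $\widetilde F$ and $\widetilde G$ are finite sums of translates $T_cM$ of objects $M\in\C^0(L)$, with $c$ in $S$ and in $S'$ respectively. Then $\sigma(\Hh(F,G))\subset S'-S$.
\end{lem}
\begin{proof}
Suppose $\sigma(W)$ misses $S'-S$. By Propositions \ref{sheaf} and \ref{double}(a), $\Hom^\flat(W,\Hh(F,G))$ is the complex of global sections of the sheaf of morphisms from $W\otimes\widetilde F$ to $\widetilde G$. The stalks of this sheaf vanish, by Proposition \ref{double}(c) and \eqref{flat}. We conclude by Corollary \ref{local}(b).
\end{proof}

\begin{thm}\label{undouble}
The functor $\T^0_L\to\C^0(L)$ is an equivalence. Moreover $\Hh(F,G)=\Hom(F,G)\otimes\one$ for $F,G\in\T^0_L$.
\end{thm}
\begin{proof}
The lemma gives $\sigma(\Hh(F,G))\subset\{0\}$, which is the last assertion. Hence $\Hom(F,G)=\Hom^\flat(F,G)$, and the functor is fully faithful.

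Let $M\in\C^0(L)$. Proposition \ref{double}(b) gives $b>0$ and $D_b\in\T_L$ with $\widetilde D_b\simeq M\oplus T_bM[-1]$. By the lemma, $\sigma(\Hh(D_b,D_b))\subset\{-b,0,b\}$. By \eqref{semi}, $\Hom(T_cD_b,D_b)=0$ for $c>b$, and so
$$\Hom(T_bD_b,D_b)=\Hom^\flat(T_bD_b,D_b)=\Hom_{\C(L)}(T_b\widetilde D_b,\widetilde D_b).$$
There is therefore a morphism $T_bD_b[-1]\to D_b$ whose image in $\C(L)$ is the identity on the common summand $T_bM[-1]$ and is zero on the other components. Its cone $D_{2b}$ lies in $\T_L$ and satisfies $\widetilde D_{2b}\simeq M\oplus T_{2b}M[-1]$. The morphism $D_b\to D_{2b}$ induces the identity on $M$.

Iterate this with $b_j=2^jb$, and put $F=\colim_jD_{b_j}\in\T_L$. Let $Z$ be the cone of $M\to\widetilde D_b\to\widetilde F$. We show that $Z$ vanishes, working in a chart $\Phi_i\otimes\mathrm{id}$.

The cone $G_j$ of $D_{b_j}\to F$ is a colimit of iterated extensions of the objects $T_{b_l}D_{b_l}$, $l\geq j$. For each of these, $\sigma_q\subset[b_j,+\infty[$ at \emph{every} point $q$ of the zero section in the chart. By (T1) the same holds for $G_j$. Now $Z$ is an extension of $\widetilde G_j$ and $T_{b_j}M[-1]$. So $\sigma_q(Z)\subset[b_j,+\infty[$ for all $j$, and $Z=0$ by Corollary \ref{local}(a).
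\end{proof}

\section{Behaviour at infinity}\label{s7}

For a non-smooth $L$, the singular support of an object of $\T^0_L$ may be unbounded in $t$. This section shows that it is harmless.

Call $G$ \emph{bounded} if it vanishes for $t\ll0$ and is constant in $t$ for $t\gg0$. Bounded objects form a thick subcategory, stable by the functors $\Phi_H$. Call $G$ \emph{tame on $O$} if every $\tau_\delta(G)$, $\delta>0$, vanishes in the quotient of $\T(O)$ by the thick subcategory generated by bounded objects. The objects which are tame on $O$ form a thick subcategory. For $a'\leq a$, the object $I_{a'}$ is a summand of $I_{a'}\otimes I_a$. So if $I_a\otimes G$ is tame, then so is $I_{a'}\otimes G$.

\begin{lem}\label{tame}
If $F\in\T^0_L$, then $I_a\otimes F$ is tame on $T^*N$ for small $a$.
\end{lem}
\begin{proof}
Near $(z,o)$ we have $\widetilde F\simeq A\otimes\widetilde M_i$. Pairing with a lens on $S^1$ gives $I_a\otimes F\simeq A\otimes I_a\otimes M_i$ near $z$. By Theorem \ref{homeo}, $M_i$ is locally a limit of bounded objects. So $L$ is covered by relatively compact open sets $O_1,\dots,O_r$ on which $I_a\otimes F$ is tame.

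Put $K_j=T^*N\setminus\bigcup_{l>j}O_l$. We show by induction on $j$ that $I_a\otimes F$ is tame near $K_j$ for small $a$. For $j=0$ it vanishes near $K_0$. Suppose that $G=I_a\otimes F$ is tame on a neighbourhood $O$ of $K_{j-1}$. Let $\chi$ have values in $[0,1]$ and compact support in $O_j$, and equal $1$ near the compact set $K_j\setminus O$. Put $H=a'\chi$. For small $a'$, the closed set
$$\supp(1-\chi)\cap\big(O^c\cup\varphi_H(O^c)\big)$$
misses $K_j$. Let $O'$ be its complement. By Lemma \ref{cut}(a), $C_H$ induces a functor $\T(O_j)\to\T(T^*N)$, and $C'_H$ induces a functor $\T(O)\to\T(O')$. Both preserve bounded objects and commute with $\tau$. So $C_HG$ and $C'_HG$ are tame on $O'$. Hence $I_{a'}\otimes G$ and its summand $I_{a'}\otimes F$ are tame on $O'$.
\end{proof}

Let $\T^\infty$ be the quotient of $\T(T^*N)$ by the torsion objects. Its morphisms are given by $\colim_c\Hom(F,T_cG)$, and two objects are isomorphic in $\T^\infty$ exactly when their interleaving distance is finite. The functor $\E\mapsto\E\boxtimes\one$, from sheaves on $N$ to $\T^\infty$, is fully faithful. Its image contains the bounded objects. We write $\Loc^\beta(N)$ for the category of $\beta$-twisted locally constant complexes.

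\begin{prop}\label{infty}
Each $F\in\T^0_L$ is isomorphic in $\T^\infty$ to $e(F)\boxtimes\one$, with $e(F)$ locally constant. The functor $e:\T^0_L\to\Loc^\beta(N)$ is fully faithful and $\Loc(N)$-linear.
\end{prop}
\begin{proof}
Choose $a$ as in Lemma \ref{tame} and $0<\delta<a$. Then $\tau_\delta(I_a\otimes F)$ factors through a bounded object. Take $C$ large.

Let $g:Z\to F$, where $Z$ vanishes for $t<C$. By \eqref{semi}, the composite of $g$ with $F\to T_{-a}I_a\otimes F[1]$ is killed by $\tau_\delta$. Hence $\tau_\delta g=\tau_\delta g_1\tau_{a-\delta}$ for some $g_1:T_{a-\delta}Z\to F$. We may iterate, and we obtain compatible morphisms $\tau_\delta g_j:T_{j(a-\delta)}Z\to T_\delta F$. So $\tau_\delta g$ factors through $\colim_jT_{j(a-\delta)}Z=0$.

Dually, let $g:F\to Z$, where $Z$ is constant in $t$ for $t>-C$. Its composite with $I_a\otimes F\to F$ is killed by $\tau_\delta$. The same iteration shows that $g\tau_\delta$ factors through $\lim_jT_{-j(a-\delta)}Z=0$.

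Apply this to $F_{>C}\to F$ and to $F\to F_{\leq-C}$. We find that $\tau_\delta(F)$ extends to $F_{\leq C}$ and lifts to $T_\delta F_{>-C}$. So $\tau_{2\delta}(F)$ factors as
$$F\longrightarrow T_\delta F_{>-C}\longrightarrow T_\delta(F_{\leq C})_{>-C}\longrightarrow T_\delta F_{\leq C}\longrightarrow T_{2\delta}F,$$
and the middle object is bounded. In $\T^\infty$ the object $F$ is thus a summand of some $\E\boxtimes\one$. Since idempotents of sheaves on $N$ split, $F\simeq e(F)\boxtimes\one$ for some sheaf $e(F)$.

Let $F_\eps$ be the image of $F$ by $t\mapsto\eps t$. Then $\RS(F_\eps)\subset\eps L$, and $F_\eps$ converges to $e(F)\boxtimes\one$ as $\eps\to0$. So $SS(e(F))\subset0_N$, and $e(F)$ is locally constant. By Theorem \ref{undouble}, $\Hom(F,G)\to\Hom(F,T_cG)$ is an isomorphism for $c\geq0$, which gives full faithfulness. Both $\T^0_L\to\T^\infty$ and $\Loc^\beta(N)\to\T^\infty$ are $\Loc(N)$-linear, so $e$ is too.
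\end{proof}

\section{The complex of sheaves $\F_L$ and the topology of $L$}\label{s8}

Fix $z\in L$ and $x=\pi(z)$. Let $Y$ be the homotopy fibre of $\pi:L\to N$. The next argument follows the pattern of \cite{Ab,Gu}.

\begin{prop}\label{morita}
Suppose that $a_L(k)=0$ and that $\alpha\in\pi^*H^2(N;k^\times)$. Then $\mu=0$ and $\alpha=0$. Moreover $H^*(Y;k)=k$, the map $\pi_1(L)\to\pi_1(N)$ is bijective, and there is a simple $\F_L\in\T^0_L$ with $e(\F_L)=k_N$.
\end{prop}
\begin{proof}
Twist by a class $\beta$ with $\alpha+\pi^*\beta=0$. Theorem \ref{undouble} and Proposition \ref{infty} give a fully faithful $\Loc(N)$-linear functor
$$e:\Loc^\mu(L)\longrightarrow\Loc^\beta(N).$$
The stalk at $z$ is corepresented in $\Loc^\mu(L)$ by a compact object $X$, with
$$\End(X)=\bigoplus_{g\in\pi_1(L)}C_*(\Omega_gL;k)[\mu(g)]\neq0 .$$
Let $\E_0\in\Loc(N)$ and $\E_0^\beta\in\Loc^\beta(N)$ corepresent the stalk at $x$. The projection formula gives $\E\otimes\E_0\simeq\E_x\otimes\E_0^\beta$ for $\E\in\Loc^\beta(N)$.

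The image of $e$ is nonzero, thick, and stable under tensor products with $\Loc(N)$. So it contains $\E_0^\beta$, and then every $\E\otimes\E_0$. Since $N$ is a finite complex, $k_N$ is a finite colimit of copies of $\E_0$. Hence the image contains every $\E$, and $e$ is an equivalence.

The compact object $e(X)$ lies in the thick subcategory generated by $\E_0^\beta$, and $\End(\E_0^\beta)$ is a twisted chain complex of $\Omega N$. So the cohomology of $\End(X)$ is bounded on one side. By the formula for $\End(X)$, this forces $\mu=0$.

Thus $k_L$ belongs to the source of $e$. Put $A=e(k_L)_x\neq0$. By linearity,
$$C^*(Y;k)=\Hom(k_L\otimes\pi^*\E_0,k_L)=\Hom(e(k_L)\otimes\E_0,e(k_L))=\End(A).$$
These are isomorphisms of algebras, the products being induced by the diagonal of $\E_0$, which is the chain complex of the path fibration. The cohomology of the left side is graded commutative. So $A$ has rank one and $H^*(Y;k)=k$. A twisted local system of rank one trivializes the twist, so $\beta=0$ and $\alpha=0$.

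We have $e\circ\pi^*=e(k_L)\otimes-$, so $\pi^*:\Loc(N)\to\Loc(L)$ is an equivalence. Its left adjoint sends $X$ to $\E_0$. Hence $H_0(\Omega L;k)\to H_0(\Omega N;k)$ is bijective, and so is the map on $\pi_1$. Finally, let $\F_L\in\T^0_L$ correspond to $\pi^*e(k_L)^{-1}$. It is simple, and $e(\F_L)=k_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
Clearly (iii) implies (i), and (i) implies (ii) by Proposition \ref{class}(b). Translating $L$ by a closed form does not change the map $L\to N$. Over $\FF_2$ the class $\alpha$ is zero, since $\FF_2^\times$ is trivial. So under (ii), Proposition \ref{morita} shows that $\pi_1(L)\simeq\pi_1(N)$, which implies (i).

Assume (i). For each field $k$ we may translate $L$ so that $a_L(k)=0$. We show by induction on the prime $p$ that $H^*(Y;\FF_p)=\FF_p$. All prime factors of the order of $\FF_p^\times$ are smaller than $p$. By induction, $\pi^*$ is therefore bijective on $H^2(-;\FF_p^\times)$, and Proposition \ref{morita} applies with $k=\FF_p$.

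It follows that $\pi$ is a homology isomorphism modulo every prime. The groups being finitely generated, it is an integral homology isomorphism. Proposition \ref{morita} now applies to every field, in particular to $\mathbb Q$. So $Y$ is acyclic over $\Z$. As $\pi$ is bijective on $\pi_1$, the space $Y$ is also the fibre of the map of universal covers, and this map is a homology isomorphism. A topological manifold has the homotopy type of a CW complex, so Whitehead's theorem gives (iii).
\end{proof}

If $L$ is exact, Theorem \ref{top} shows that Proposition \ref{morita} applies to the given field $k$. The object $\F_L$ that it provides satisfies (\ref{m1}) and (\ref{m2}) of the main theorem.

\section{Uniqueness, Floer cohomology and product}\label{s9}

From now on the sheaves are untwisted.

\begin{proof}[Proof of (\ref{m4}) of Theorem \ref{main}]
Let $F$ satisfy (\ref{m1}) and (\ref{m2}). By Corollary \ref{unique} it is locally $T_cM_i[d]$. The number $c$ is locally constant on $L$, hence constant. So $T_{-c}F\in\T^0_L$ and $e(T_{-c}F)\simeq k_N$. Since $e$ is fully faithful, $F\simeq T_c\F_L$.

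The locally constant sheaves on $N$ with values in $\T$ form the category $\T_{0_N}$. Let $\Theta:\T_{0_N}\to\T_L$ be the functor $\V\mapsto\F_L\otimes\V$. Let $\C_o\subset\T(\{o\})$ be the category of germs with $\RS$ in $0_{S^1}$. By Proposition \ref{hom}, Corollary \ref{local}(a) and Proposition \ref{double}(c), both $\C_o$ and each stalk $\C_z$ are the idempotent completion of the category with objects $W\in\T$ and morphisms $\Hom^\flat$. So the functor $\F_L\boxtimes-$ identifies $\C$ with the constant sheaf with stalk $\C_o$, and $\C(L)$ with $\Loc(L;\C_o)$.

The same holds for $0_N$ and $\one_N$. Under these identifications $\widetilde{\Theta\V}=\pi^*\widetilde\V$, as this holds naturally over the open sets where $\V$ is constant. Now $\pi$ is a homotopy equivalence. Applying Proposition \ref{double} to $L$ and to $0_N$, we get two facts:
\begin{itemize}
\item $\Theta$ induces isomorphisms on $\Hom^\flat$;
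\item every object of $\C(L)$ is a summand of some $\widetilde{\Theta\V}$.
\end{itemize}
By the first, the cone $Z$ of $\Hh(\V,\V')\to\Hh(\Theta\V,\Theta\V')$ satisfies $\Hom^\flat(W,Z)=0$ for all $W$. So $Z=0$ by Corollary \ref{local}(b), and $\Theta$ is fully faithful. By the second, if $G\in\T_L$ is right orthogonal to the image of $\Theta$, then $\widetilde G=0$ in $\C(L)$, and so $G=0$. Since $\Theta$ preserves colimits, it is an equivalence.
\end{proof}

\begin{proof}[Proof of (\ref{m3}) and (\ref{m5}) of Theorem \ref{main}]
The formula for $\Hh(\F_L,\F_L)$ follows from Theorem \ref{undouble} and Proposition \ref{infty}. We have
$$FH^*(L_0,L_1;a,+\infty)=H^*\Hom(T_a\F_{L_0},\F_{L_1}),$$
and we define the product to be composition. It is associative. In the limit $a\to-\infty$ we obtain the morphisms in $\T^\infty$, where every $\F_L$ is isomorphic to $\one_N$. This gives $H^*(N;k)$ with its cup product.

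For a smooth brane, the quantization of \cite{Gu,V} satisfies (\ref{m1}) and (\ref{m2}). So it coincides with ours for a suitable translation. The main theorem of \cite{V} then identifies our groups and our product with filtered Floer cohomology and the pant product.

Finally let $L_0$ and $L_1$ be transverse, so that $L_0\cap L_1$ is finite, and put $Z=\Hh(\F_{L_0},\F_{L_1})$. Propositions \ref{sheaf} and \ref{double}(a), applied on $L_0$, give
$$\Hom^\flat(W,Z)=\bigoplus_{z\in L_0\cap L_1}\Hom_{\G_z}(W\otimes\widetilde\F_{L_0},\widetilde\F_{L_1}).$$
Quantize a common chart at $z$. By Corollaries \ref{local}(c) and \ref{unique}, the two sheaves become shifted translates of $\one_N$ and of $k_{\{x\}\times[0,+\infty[}$. Apply the first formula of Proposition \ref{hom} with $Q=N\times S^1$. The restriction of a lens to $\{x\}\times S^1$ is a lens. So by \eqref{lens}, the term of index $z$ is $\Hom^\flat(W,T_{c_z}\one[d_z])$ for some $(c_z,d_z)$.

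By Corollary \ref{local}(b), $\sigma(Z)$ is contained in the finite set of the $c_z$. Taking $W=T_c\one$ computes the graded pieces of $Z$. We find that $Z$ is an iterated extension of the $T_{c_z}\one[d_z]$, that is, a filtered complex with one generator for each intersection point.
\end{proof}

\section{Other applications and questions}\label{s10}

\begin{proof}[Proof of Corollary \ref{cors}]
(a) View $\R^{2n}=T^*\R^n$ as an open subset of $T^*S^n$. The projection $L\to S^n$ is null-homotopic, so none of the conditions of Theorem \ref{top} holds.

(b) This follows from (\ref{m3}) of the main theorem. Note that disjoint Lagrangians are transverse.

(c) Take $k=\FF_2$, and make no assumption on $a_L$. The simple objects of $\C$ have no nontrivial automorphisms. So by Corollary \ref{unique} they form a principal bundle $\mathcal P$ over $L$ with discrete group $\R\times\Z$. This group acts on $\T$ by the functors $T_c[d]$. The tensor product defines a morphism to $\C$ from the associated locally constant sheaf of categories $\mathcal P\times^{\R\times\Z}\T$. The latter has a global section, induced from a point, whose stalk is
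$$\bigoplus_{g\in\pi_1(L)}C_*(\Omega_gL;k)\otimes T_{a_L(g)}\one[\mu(g)]\neq0,$$
where $\mu$ denotes the class of $(d_{ij})$. Its image in $\C(L)$ has nonzero stalks. Proposition \ref{double}(b), which does not use exactness, gives $D\in\T_L$ with $\RS(D)=L$.

Choose $\eps>0$ with $\tau_\eps(D)\neq0$. Suppose that a Hamiltonian $H$ of Hofer norm less than $\eps$ displaces $L$. After reparametrizing and adding a function of time, we may assume $0\leq H\leq\eps$. By (T3), $\tau_\eps(D)$ factors through a morphism $D\to\Phi_HD$. This morphism is zero by (T2), a contradiction.
\end{proof}

Two questions remain open. We do not know whether $\F_L$ is always a limit of quantizations of smooth Lagrangians, that is, whether an exact $C^0$-Lagrangian defines an element of the completion studied in \cite{GV}. Nor do we know whether Theorem \ref{homeo} holds over $\Z$, since Proposition \ref{rigid} uses barcodes. A positive answer to the second question would show that $a_L(k)$ does not depend on $k$.

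\end{document}
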